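# Exact Matroid Intersection with Near-Linear Dependence on the Ground Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves matroid intersection exactly with $\tilde O(n+r\min\{\sqrt n,\,r^{3/4}\})$ rank queries, where $n$ is the size of the ground set and $r$ is the optimum. This improves the $\tilde O(n\sqrt r)$ bound of Chakrabarty, Lee, Sidford, Singla and Wong, and is optimal up to logarithmic factors for $n\ge r^{7/4}$. For matroids given by $k\times n$ matrices we obtain $\tilde O(nk+k^3)$ time, without fast matrix multiplication. Both near-linear leading terms extend to the weighted problem.

## 1. Introduction

Let $M_1,M_2$ be matroids on a set $E$ of size $n$. The matroid intersection problem asks for a common independent set of maximum size $r$. The notation $\tilde O$ hides polylogarithmic factors.

### Previous results

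**Rank oracle.** The best exact bound is $O(n\sqrt r\log n)$ queries, due to Chakrabarty, Lee, Sidford, Singla and Wong [CLSSW19]. For integer weights at most $c_{\max}$, Tu [Tu22] uses $\tilde O(nr^{3/4}\log c_{\max})$ queries. Near-linear bounds are known for $(1-\varepsilon)$-approximation [CLSSW19, Qua24, BT25, HK26]. They contain a term $n/\varepsilon$, and exactness requires $\varepsilon<1/r$.

**Linear matroids.** For $k\times n$ matrices, Cunningham [Cun86] obtained $\tilde O(nk^2)$ time and Harvey [Har09] obtained $O(nk^{\omega-1})$. Cheung, Kwok and Lau [CKL13] refined this to $\tilde O(\mathrm{nnz}+nr^{\omega-1})$, where nnz counts the nonzero entries. With weights, Gabow and Xu [GX96] obtained $\tilde O(nk^{(7-\omega)/(5-\omega)}\log c_{\max})$.

Terao [Ter26] gave $(1-\varepsilon)$-approximations in $\tilde O_\varepsilon(\mathrm{nnz}+r^\omega)$ time and asked for an exact analogue. The obstacle he identified is the product of a $k\times n$ matrix with an $n\times k$ matrix. For $n=k^a$ with $a\ge1$, even the recent bounds of Uznański [Uzn26] give only $nk^{1+1/(4a)+o(1)}$ for this product.

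### New results

All algorithms below are randomized and succeed with probability at least $1-1/n$.

**Theorem 1.** A maximum common independent set can be found in polynomial time with
$$\tilde O\big(n+r\cdot\min\{\sqrt n,\ r^{3/4}\}\big)$$
rank queries.

**Theorem 2.** For two $k\times n$ matrices over any field, a maximum common independent set can be found with $\tilde O(nk+k^3)$ operations. It can also be found with $\tilde O(\mathrm{nnz}+nr+r^3)$ operations.

**Theorem 3.** For integer weights in $[0,c_{\max}]$, where $2\le c_{\max}\le 2^n$, a maximum-weight common independent set can be found with $\tilde O((n+r^{O(1)})\log c_{\max})$ rank queries. For $k\times n$ matrices, $\tilde O((nk+k^{O(1)})\log c_{\max})$ operations suffice.

Theorem 1 is a polynomial improvement whenever $n^{\epsilon}\le r\le n^{1-\epsilon}$. For $n\ge r^{7/4}$ it is optimal up to logarithmic factors. Indeed, two matroids of rank at most one encode set disjointness, so $\Omega(n)$ queries are necessary [KS92]. Adding coloops extends this lower bound to every $r\le n/2$.

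Theorem 2 avoids the matrix product and is near-linear in the size of a dense input when $n\ge k^2$. It does **not** reach Terao's target $\tilde O(\mathrm{nnz}+r^\omega)$, which remains open. We also obtain no improvement when $r=\Theta(n)$, or for independence oracles.

### Approach

We start from Quanrud's reweighting framework [Qua24], which Terao also uses and whose idea goes back to Clarkson [Cla95] and Assadi [Ass24]. The framework repeatedly proposes a dual solution and doubles the weights of the elements it fails to cover. Reaching additive error $d$ takes $\tilde O(r/d)$ rounds, and each round scans all of $E$.

We replace the scans by predictions. Each element predicts which side of the dual covers it by imitating the elements of a known solution, using the halving algorithm [Lit88]. Group tests find the wrong predictions at polylogarithmic cost each. An element that is often wrong is checked exponentially less often, so each element costs only polylogarithmically many queries in total.

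The danger is that we stop checking the elements of an optimal solution. Section 3 shows that, on average, these elements are predictable. Its proof adapts the random-function induction that Razborov [Raz92] used to bound submodular complexity measures.

We also find augmenting paths by sampling. For graphs this idea is due to Karger and Levine [KL15], and it was recently combined with reweighting in [Li26, LLZ26].

## 2. Preliminaries

Write $\rho_i$ and $\mathrm{cl}_i$ for rank and closure in $M_i$, and write $f(S)=\sum_{e\in S}f(e)$. Assume that $n$ exceeds a large constant and that $r\ge1$. Let $R$ be a known integer with $r\le R\le n$. Set
$$\lambda=\lceil 20\log_2 n\rceil,\qquad \kappa=5000\lambda^4,\qquad \gamma=\frac1{2\kappa}.$$

**Lemma 1.** Let $\zeta_1,\dots,\zeta_T\in[0,1]$ be revealed in sequence, and let $p_t$ be the expectation of $\zeta_t$ given the past. With probability at least $1-2e^{-\lambda}$,
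$$\sum\zeta_t\le 2\sum p_t+\lambda\qquad\text{and}\qquad\sum p_t\le2\sum\zeta_t+2\lambda.$$

*Proof.* By convexity, the conditional expectations of $e^{\zeta_t}$ and $e^{-\zeta_t}$ are at most $e^{2p_t}$ and $e^{-p_t/2}$. Hence $\exp\sum(\zeta_t-2p_t)$ and $\exp\sum(p_t/2-\zeta_t)$ have expectation at most 1. Apply Markov's inequality. ∎

The exchange graph of a common independent set $I$ has the following arcs, for $e\notin I$ and $f\in I$:

- from the source to $e$ if $I+e$ is independent in $M_1$, and from $f$ to $e$ if $I-f+e$ is;
- from $e$ to the sink if $I+e$ is independent in $M_2$, and from $e$ to $f$ if $I-f+e$ is.

We use two routines from [CLSSW19]. On a ground set $C$, each takes $O(|C|\log n)$ rank queries. The first computes all distances from the source. The second performs a blocking phase, which augments $I$ and strictly increases the source–sink distance, if it is finite.

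**Lemma 2.** Given $C\subseteq E$ and an integer $h\ge1$, one can find with $O(h|C|\log n)$ rank queries a common independent set $I\subseteq C$ and sets $F_1,F_2\subseteq I$ such that
$$C\subseteq \mathrm{cl}_1(F_1)\cup \mathrm{cl}_2(F_2),\qquad |F_1|+|F_2|\le |I|+r/h.$$

*Proof.* The source–sink distance is even, so it exceeds $2h$ after $h$ blocking phases. Let $\Lambda_j\subseteq I$ be the layer at distance $2j$. Choose $1\le j\le h$ with $|\Lambda_j|\le r/h$. Put $F_1=I\setminus\bigcup_{i<j}\Lambda_i$ and $F_2=\bigcup_{i\le j}\Lambda_i$.

An element of $C\setminus I$ outside $\mathrm{cl}_1(F_1)$ has distance at most $2j-1$. It therefore has no arc to the sink, and all its out-neighbours lie in $F_2$. So it belongs to $\mathrm{cl}_2(F_2)$. ∎

## 3. Nearly tight independent sets have similar histories

This section concerns one matroid, with ground set $N$ and rank function $\rho$. Let $P\ne\emptyset$ and $Q$ be independent, and let $S_1,\dots,S_T\subseteq N$ be arbitrary. The *history* $\chi(x)\in\{0,1\}^T$ records which of these sets contain $x$. Define the nonnegative numbers
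$$g=\rho(N)-|P|,\qquad \epsilon_t=2\rho(S_t)-|P\cap S_t|-|Q\cap S_t|.$$

**Lemma 3.** At most $2g+2\sum_t\epsilon_t$ elements of $Q$ have a history that does not occur in $P$.

*Proof.* For $q:N\to\mathbb Z_{\ge0}$, put $\hat\rho(q)=\sum_{j\ge1}\rho(\{q\ge j\})$. Then $\hat\rho(q)\ge q(I)$ for every independent set $I$. Submodularity gives
$$\hat\rho(q)+\hat\rho(q')\ge\hat\rho(\max(q,q'))+\hat\rho(\min(q,q')).\tag{1}$$

Let $\chi_t(x)$ be the first $t$ bits of $\chi(x)$, and let $|\chi_t(x)|$ be their sum. For a uniformly random function $\xi:\{0,1\}^t\to\{0,1\}$, define
$$q_t(x)=|\chi_t(x)|+\xi(\chi_t(x)).$$
We claim that
$$\mathbb E\,\hat\rho(q_t)\le \tfrac12\rho(N)+\sum_{i\le t}\rho(S_i).\tag{2}$$

For $t=0$, the function $q_0$ is constantly 0 or constantly 1 with equal probability, so (2) holds.

For $t\ge1$, split $\xi$ according to the last bit of its argument. This gives independent copies $q,q'$ of $q_{t-1}$ such that $q_t=q$ outside $S_t$ and $q_t=q'+1$ on $S_t$. Let $L_j=\{q\ge j\}$ and $L'_j=\{q'\ge j\}$. Since $q\le q'+1$, we have $L_j\subseteq L'_{j-1}$. Hence
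$$\{q_t\ge j\}=L_j\cup(L'_{j-1}\cap S_t),$$
and the two sets on the right intersect in $L_j\cap S_t$. By submodularity,
$$\rho(\{q_t\ge j\})\le\rho(L_j)+\rho(L'_{j-1}\cap S_t)-\rho(L_j\cap S_t).$$
Take expectations and sum over $j\ge1$. The sets $L_j$ and $L'_j$ have the same distribution, so the last two terms telescope to $\rho(S_t)$. This proves (2).

Now take $t=T$. Obtain $\xi'$ from $\xi$ by flipping its value on every history that occurs in $P$. Then $\xi'$ is also uniform. Let $q,q'$ be the functions defined by $\xi,\xi'$, and let $Q_0$ be the set of elements counted in the lemma.

On $P$ we have $\max(q,q')=|\chi|+1$. Also $\min(q,q')\ge|\chi|$ everywhere, and $\min(q,q')=|\chi|+\xi(\chi)$ on $Q_0$. Thus (1) and (2) give
$$\rho(N)+2\sum_t\rho(S_t)\ \ge\ |P|+\sum_t|P\cap S_t|+\sum_t|Q\cap S_t|+\tfrac12|Q_0|.$$
Rearranging proves the lemma. ∎

Let $D(x)$ be the least Hamming distance from $\chi(x)$ to the history of an element of $P$.

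**Lemma 4.** $\displaystyle\sum_{x\in Q}D(x)\le 4Tg+4\ln(2|P|)(1+\ln T)\sum_t\epsilon_t$.

*Proof.* Fix $i\in\{1,\dots,T\}$. Keep each index $t$ independently with probability $p=\min\{1,\ln(2|P|)/i\}$. If $D(x)\ge i$, the kept indices distinguish $x$ from all of $P$ with probability at least $1-|P|(1-p)^i\ge1/2$. Applying Lemma 3 to the kept sets and taking expectations gives
$$|\{x\in Q:D(x)\ge i\}|\le4g+\frac{4\ln(2|P|)}{i}\sum_t\epsilon_t.$$
Sum over $i$. ∎

## 4. Reweighting without scanning

Fix a nonempty set $P\subseteq E$ of *anchors* and a number of rounds $T\le n^7$.

A *test* is a triple $(A,B,Z)$ with $A,B\subseteq E$ and $Z\subseteq P$. Anchors in $Z$ have *side* 1, and the other anchors have side 2. The elements of $U=E\setminus(A\cup B)$ are *uncovered*.

Each element $e$ stores two counters $m(e)$ and $\nu(e)$, initially 0, and a candidate set $V(e)\subseteq P$, initially $P$. Its *level* is $j(e)=\lfloor m(e)/\kappa\rfloor$. Given a test:

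- The element $e$ *predicts* the majority side of $V(e)$, with ties going to side 1.
- It is *wrong* if it predicts 1 and $e\notin A$, or predicts 2 and $e\notin B$. Let $W$ be the set of wrong elements, so that $U\subseteq W$.
- Its *label* is its prediction if it is not wrong, and the opposite side if it is wrong.

We will often use the following consequence.

> **(L)** A covered element with label 1 lies in $A$. A covered element with label 2 lies in $B$.

**A round on a test.** Draw one fresh integer $J\ge0$ with $\Pr[J\ge j]=2^{-j}$. Call the elements of level at most $J$ *active*. For each active $e$:

1. Delete from $V(e)$ the anchors whose side differs from the label of $e$.
2. If $e$ is wrong, increase $m(e)$ by one. We call this a *mistake*. If $e$ is uncovered, also increase $\nu(e)$ by one.
3. If $V(e)$ is empty or the level of $e$ has just increased, reset $V(e)=P$.

Define
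$$\psi(e)=2^{\nu(e)}(1-\gamma)^{m(e)},\qquad w(e)=2^{-j(e)}\psi(e).$$
A test is *light* if, just before its round,
$$w(U)\le\gamma\, w(W)+w(E)/T.$$

Let $u(e)$ be the number of rounds in which $e$ is uncovered. Let $D(e)$ be the minimum, over anchors $p$, of the number of rounds in which the label of $e$ differs from the side of $p$. Both counts include the rounds in which $e$ is inactive.

**Lemma 5.** Suppose each test is chosen, possibly adaptively and randomly, before its value of $J$ is drawn. With probability at least $1-n^{-10}$, the following hold for every $e$.

(a) $m(e)\le\kappa\lambda$.

(b) If all tests are light, then $u(e)\le8\lambda+D(e)/(72\lambda^2)$.

*Proof.* Except with probability $T2^{-\lambda}$, every round has $J<\lambda$. Then an element of level $\lambda$ is never active, which proves (a).

For (b), stop the process just before the first test that is not light. In one round, the expected change of $\psi(E)$ is
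$$(1-2\gamma)w(U)-\gamma\, w(W\setminus U)\le w(U)-\gamma\, w(W)\le\psi(E)/T.$$
So the final value of $\psi(E)$ has expectation at most $3n$. Except with probability $3\cdot2^{-\lambda}$, it is at most $2^{2\lambda}$. By (a), $(1-\gamma)^{m(e)}\ge2^{-\lambda}$. Hence $\nu(e)\le3\lambda$ for all $e$.

Let $s=2^{j(e)}$ for the final level of $e$. Whenever $e$ is uncovered, $\nu(e)$ increases with conditional probability at least $1/s$. Lemma 1 gives
$$u(e)\le s\,(2\nu(e)+2\lambda)\le8\lambda s.\tag{3}$$

Suppose the final level is $j+1\ge1$. Then $e$ made $\kappa$ mistakes at level $j$, starting from $V(e)=P$. Each mistake deletes at least half of $V(e)$, and $|P|<2^\lambda$. So $V(e)$ went from $P$ to empty at least $\kappa/\lambda$ times at this level, and every anchor was deleted that often.

At level $j$, an anchor $p$ is deleted only in a round where its side differs from the label of $e$ and $J\ge j$. Apply Lemma 1 to these events, for all triples $(e,p,j)$ with $j<\lambda$. Taking $p$ to be the best anchor gives
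$$\kappa/\lambda\le2^{1-j}D(e)+\lambda.$$
Thus $s=2^{j+1}\le8\lambda D(e)/\kappa$. In all cases $s\le1+8\lambda D(e)/\kappa$, and substituting into (3) proves (b). The failure probabilities sum to less than $n^{-10}$. ∎

The next lemma connects this process to Section 3.

**Lemma 6.** Let $P$ and $Q$ be independent in $M_1$, with $|P|\le|Q|$. Suppose $Z_t\subseteq A_t$ in each of the $T$ rounds. Put $u_t=|Q\cap U_t|$ and
$$\delta_t=2\rho_1(A_t)-|Z_t|-|Q\setminus B_t|+3u_t.$$
Then $\delta_t\ge0$, and
$$D(Q)\le4T(|Q|-|P|)+4\lambda^2\sum_t\delta_t.$$

*Proof.* Restrict $M_1$ to the disjoint union of $P$ and $Q$, using parallel copies of common elements, and truncate it to rank $|Q|$. Let $S_t$ consist of $Z_t$ in the copy of $P$, together with the elements of label 1 in the copy of $Q$.

By (L), $\rho(S_t)\le\rho_1(A_t)+u_t$ and $|Q\cap S_t|\ge|Q\setminus B_t|-u_t$. Hence $0\le\epsilon_t\le\delta_t$. Apply Lemma 4. ∎

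## 5. Halving the gap

A *phase* receives an integer $1\le d\le R$ and a nonempty common independent set $P$ with $r-|P|<2d$. Its goal is a common independent set $I$ with $r-|I|<d$.

The phase starts with $I=P$ and never decreases $|I|$. It runs a fresh copy of the process of Section 4, with anchors $P$, for
$$T=\lfloor32\lambda R/d\rfloor+1$$
rounds. Call a test *valid* if
$$Z\subseteq A,\qquad P\setminus Z\subseteq B,\qquad\rho_1(A)+\rho_2(B)\le|I|+d/2.$$

**Lemma 7.** On the event of Lemma 5, if all $T$ tests are valid and light, then the phase ends with $r-|I|<d$.

*Proof.* Suppose not. Then every test has $\rho_1(A)+\rho_2(B)\le r-d/2$. Let $Q$ be an optimal solution. Then $u_t\ge d/2$ for every $t$, so $u(Q)=\sum_t u_t\ge Td/2$.

Both $P$ and $Q$ are independent in $M_2$. So $|Z_t|\ge|P|-\rho_2(B_t)$ and $|Q\setminus B_t|\ge r-\rho_2(B_t)$. It follows that
$$\delta_t\le(2r-d)-|P|-r+3u_t\le d+3u_t\le5u_t.$$
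Also $4T(r-|P|)\le8Td\le16u(Q)$. Lemma 6 therefore gives $D(Q)\le36\lambda^2u(Q)$.

Summing Lemma 5(b) over $Q$ gives $u(Q)\le8\lambda r+u(Q)/2$. Hence $Td/2\le u(Q)\le16\lambda r$, contradicting the choice of $T$. ∎

We give two ways to produce valid light tests. The first suits large $d$ and the second suits small $d$.

### 5.1 Solving a sample

Before each round, draw $2\lambda RT$ independent samples from $E$ in proportion to $w$. Let $C$ consist of these samples and $P$. Apply Lemma 2 to $C$ with $h=\lceil2R/d\rceil$, and replace $I$ by the resulting solution if that is larger. Use the test
$$A=\mathrm{cl}_1(F_1),\qquad B=\mathrm{cl}_2(F_2),\qquad Z=P\cap A.$$

This test is valid. There are at most $(n+1)^{2R}\le e^{\lambda R}$ possible pairs $(F_1,F_2)$. A fixed pair with $w(U)>w(E)/T$ covers all the samples with probability at most $e^{-2\lambda R}$. So the test is light except with probability $e^{-\lambda}$.

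### 5.2 Searching for augmenting paths

A *probe* of a test draws independent samples and returns an uncovered sample if there is one. We use either of two kinds.

- **Probe I:** if $W\ne\emptyset$, draw $\lambda/\gamma$ samples from $W$ in proportion to $w$.
- **Probe II:** draw $\lambda T$ samples from $E$ in proportion to $w$.

If the test is not light, either probe returns an uncovered element except with probability $e^{-\lambda}$.

For $e\in\mathrm{cl}_i(I)$, let $C_i(e)$ be the unique minimal subset of $I$ that spans $e$ in $M_i$. A *search* maintains sets $X\subseteq Y\subseteq I$ and uses
$$A=\mathrm{cl}_1(I\setminus X),\qquad B=\mathrm{cl}_2(Y).$$
It starts with $X=Y=\emptyset$ and $Z=P$, and repeats the following steps.

1. While $Z\not\subseteq A$, remove from $Z$ an element $e\notin A$. If also $e\notin B$, go directly to Step 3 with this $e$.
2. Probe $(A,B,Z)$. If the probe returns an element $e$, go to Step 3. Otherwise perform a round on this test. End the phase if this was round $T$, and otherwise repeat Step 2.
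3. If $I+e$ is independent in $M_2$, augment $I$ by Lemma 8 and start a new search. Otherwise add the elements of $C_2(e)\setminus Y$ to $Y$, recording $e$ as their *parent*. If now $|Y\setminus X|>d/2$, set $X=Y$.

Within a search, $B$ only grows, and Step 3 puts $e$ into $B$. So at Step 2 we have $Z\subseteq A$ and $P\setminus Z\subseteq B$. Moreover,
$$\rho_1(A)+\rho_2(B)=|I|+|Y\setminus X|\le|I|+d/2.$$
Thus all tests are valid.

**Lemma 8.** When Step 3 finds that $I+e$ is independent in $M_2$, we can enlarge $I$ by removing $\ell$ elements and adding $\ell+1$, for some $\ell\le2r/d$.

*Proof.* Every element $e'$ processed in Step 3 is uncovered at that time, and hence lies outside $I$. If $I+e'$ is dependent in $M_1$, then $C_1(e')$ meets $X$. In that case, let the parent of $e'$ be an element of $C_1(e')$ that entered $Y$ earliest. This parent belongs to $X$ when $e'$ is processed.

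Following parents backwards from $e$ gives a sequence
$$e_0,f_1,e_1,\dots,f_\ell,e_\ell=e$$
in chronological order, with $I+e_0$ independent in $M_1$. Let
$$I'=(I\setminus\{f_1,\dots,f_\ell\})\cup\{e_0,\dots,e_\ell\}.$$

The set $C_1(e_i)$ contains $f_i$ and no earlier $f_j$. So in $M_1$ the set $I'$ spans $f_\ell,\dots,f_1$ in turn, and hence spans $I+e_0$.

The set $C_2(e_{i-1})$ contains $f_i$ and no later $f_j$. So in $M_2$ the set $I'$ spans $f_1,\dots,f_\ell$ in turn, and hence spans $I+e_\ell$.

Since $|I'|=|I|+1$, the set $I'$ is independent in both matroids. Finally, the $f_i$ enter $X$ in different updates, and each update adds more than $d/2$ elements. So $\ell\le2r/d$. ∎

A phase has at most $2d$ searches. Each execution of Step 3 enlarges $Y$ or ends the search, so the phase makes at most
$$2d(r+1)+T\tag{4}$$
probes. By a union bound, all rounds use light tests except with probability $n^{-10}$.

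## 6. Rank queries: proof of Theorem 1

We always know small sets that span $A$ and $B$. Therefore $O(1)$ rank queries decide whether a given set is contained in $A$, or in $B$.

The predictions are known without queries. Splitting a set according to its predictions, we can decide with $O(1)$ queries whether it contains a wrong element. Binary search then finds the first wrong element of any ordered list with $O(\log n)$ queries.

**Rounds.** List the wrong active elements, and check which of them are uncovered. This determines all updates. By Lemma 5(a), all rounds of a phase together cost $O((T+n\kappa\lambda)\log n)=\tilde O(n)$ queries.

**A phase using Section 5.1.** There are $T=\tilde O(R/d)$ calls to Lemma 2, each with $|C|=\tilde O(R^2/d)$ and $h=O(R/d)$. The phase costs
$$\tilde O(n+R^4/d^3).\tag{5}$$

**A phase using Section 5.2.** Use Probe I. To sample from $W$, order $E$ by drawing without replacement in proportion to $w$, and find the first wrong element. It has the required distribution, so a probe costs $\tilde O(1)$ queries.

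Each removal in Step 1 costs $O(\log n)$ queries. The set $C_i(e)$ meets $S\subseteq I$ exactly when $e\notin\mathrm{cl}_i(I\setminus S)$. So binary search also finds each new element of $Y$, and each parent, with $O(\log n)$ queries. By (4), the phase costs
$$\tilde O(n+Rd).\tag{6}$$

**The algorithm.** The greedy algorithm finds a common independent set $P$ with $|P|\ge r/2$ in $O(n)$ queries. Set $R=\min\{n,2|P|\}$. Run phases for the powers of two $d\le R$, in decreasing order. By Lemma 7, each phase supplies a correct input to the next, and the phase $d=1$ returns an optimum.

Using (5) when $d>R^{3/4}$ and (6) otherwise gives $\tilde O(n+r^{7/4})$ queries.

It remains to obtain $\tilde O(n+r\sqrt n)$. If $R\le\sqrt n$, use (6) in every phase. Otherwise, first apply Lemma 2 with $C=E$ and $h=\lceil R/\sqrt n\rceil$. This costs $\tilde O(r\sqrt n)$ queries, and
$$r\le|F_1|+|F_2|\le|I|+\sqrt n.$$
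Starting from the larger of $I$ and $P$, only the phases with $d\le\sqrt n$ are needed. Run them using (6). Choosing the better of the two strategies proves Theorem 1. ∎

## 7. Linear matroids: proof of Theorem 2

Write $M_i[e]$ for the column of $e$. By adding zero columns, assume $n\ge k$, and set $R=k$.

As in [CKL13, Ter26], we draw random scalars from a large set, here of size at least $n^{20}$. A small finite field is first extended, at polylogarithmic cost per operation.

Start from one element whose two columns are nonzero. Run every phase by Section 5.2, with Probe II. We show that a phase costs $\tilde O(nk+k^3)$.

**Span tests.** We use a group version of Terao's Freivalds-style test. Give each element a random scalar $\alpha_e$. Let $x$ be a random combination of a basis of the linear forms that vanish on a subspace $H$. Then
$$x\Big(\sum_{e\in S}\alpha_eM_i[e]\Big)$$
is zero if all these columns lie in $H$. Otherwise it is a nonzero polynomial of degree two in the random scalars, and vanishes with probability at most $2n^{-20}$.

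The scalars can be reused. The execution in which all span tests are answered correctly does not depend on them, and we take a union bound over its tests.

A *list* is a balanced binary tree with elements at its leaves. Each node stores the sums of $\alpha_eM_1[e]$ and of $\alpha_eM_2[e]$ over its subtree. Insertion, deletion and concatenation cost $\tilde O(k)$. Given $x$, so does finding an element whose column is outside $H$, or learning that none exists.

**Augmentations.** For $i=1,2$, maintain an invertible $k\times k$ matrix $G_i$ whose columns include those of $I$, together with $G_i^{-1}$. Removing an element from $I$ leaves $G_i$ unchanged. Adding an independent element replaces a column not belonging to $I$, which is a rank-one update costing $O(k^2)$.

Computing one set $C_1(e)$ also costs $O(k^2)$. We do this only while tracing the sequence in Lemma 8. The augmentations of a phase involve $O(d(1+r/d))=O(k)$ elements in total, so they cost $O(k^3)$.

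**Steps 1 and 3.** The form for $A$ is a random combination of the rows of $G_1^{-1}$ other than those corresponding to $I\setminus X$. The form for $B$ is a random combination of the rows of $G_2^{-1}$ other than those corresponding to $Y$. Each is updated in $O(k)$ time per element entering $X$ or $Y$. Keep $Z$ in a list.

In the form for $B$, keep the terms corresponding to $I\setminus Y$ in a binary tree of partial sums. Keep the sum of the other terms separately. That sum tests whether $I+e$ is independent in $M_2$. If it is dependent, the tree lists $C_2(e)\setminus Y$ at cost $\tilde O(k)$ per element.

This work costs $\tilde O(k^2)$ per search, and hence $\tilde O(k^3)$ per phase.

**Probes.** The weights $w(e)$ have polylogarithmic bit length and change only at mistakes. With a tree of partial sums, drawing a sample costs $\tilde O(1)$, and testing it costs $O(k)$. Since $T=\tilde O(k/d)$, by (4) all probes cost
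$$\tilde O\big((dk+T)\,Tk\big)=\tilde O(k^3).$$

**Rounds.** Group the elements by the pair $(j(e),V(e))$, and keep each group in a list. We claim that there are only $O(k\lambda)$ groups.

Fix a level $j$. Since its last reset, an element of level $j$ has been active in exactly the rounds with $J\ge j$. So, for some $i\ge0$, its candidate set consists of the anchors whose sides in the last $i$ such rounds form a particular string. Any two sets of this form are nested or disjoint. Hence there are at most $2|P|\le2k$ distinct nonempty ones, which proves the claim.

In a round, compute the prediction of each active group and extract its wrong elements. The remaining members have the same label, so one update of the candidate set serves all of them. Concatenate groups whose pairs have become equal. Then update and reinsert each wrong element individually.

A round thus costs $\tilde O(k^2)$, plus $\tilde O(k)$ per mistake. Including the initial list, the total for the phase is
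$$\tilde O(Tk^2+nk)=\tilde O(k^3+nk).$$
There are $O(\log k)$ phases, which proves the first bound.

**Replacing $k$ by $r$.** We use the compression of [CKL13, Lemma 2.9]. Given $\ell$, it replaces the rows of a matrix by $O(\ell)$ linear combinations of them, in $\tilde O(\mathrm{nnz})$ time. Any fixed independent set of at most $\ell$ columns stays independent with probability $1-O(n^{-1/3})$.

For $\ell=1,2,4,\dots$, compress both matrices and solve the compressed instance, keeping the best of a constant number of repetitions. The answer is independent in the original matrices, and with high probability has size at least $\min\{\ell,r\}$. Stop when its size is less than $\ell$. This happens for some $\ell\le2r$, and the answer is then optimal. The total cost is $\tilde O(\mathrm{nnz}+nr+r^3)$. ∎

## 8. Weights: proof of Theorem 3

Choose $R$ as in Section 6 or 7. Delete the elements that are loops in either matroid, add $R$ coloops of weight zero, and truncate both matroids to rank $R$. Let $n$ denote the new size of the ground set, padding with parallel copies of a new element if it has decreased. It now suffices to find a maximum-weight common basis, and we know one common basis.

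### 8.1 Certificates

Let $c$ be an integer weight function, $I$ a common basis, and $\phi:I\to\mathbb Z$. Define
$$a(e)=\min_{i\in C_1(e)}\phi(i),\qquad b(e)=\min_{j\in C_2(e)}\big(c(j)-\phi(j)\big),\qquad v=\max(c-a-b,\,0).$$
Each set $\{a\ge\theta\}$ is the closure in $M_1$ of its intersection with $I$, and likewise for $b$ in $M_2$. So every common basis $Q$ satisfies
$$a(Q)\le a(I),\qquad b(Q)\le b(I),\qquad a(I)+b(I)=c(I).\tag{7}$$

We say that $(I,\phi)$ *certifies* $C\supseteq I$ if $v=0$ on $C$. Equivalently,
$$\phi(j)\le\phi(i)+c(j)-c(e)\quad\text{for all }e\in C,\ i\in C_1(e),\ j\in C_2(e).$$
By Frank's weight-splitting theorem [Fra81], such a $\phi$ exists exactly when $I$ has maximum weight within $C$. Such an $I$ can be found in time polynomial in $|C|$.

View each inequality as an arc from $i$ to $j$ of length $c(j)-c(e)$. We always take $\phi(j)$ to be the least length of a path ending at $j$, allowing the empty path.

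### 8.2 Small weights

**Lemma 9.** If $|c(e)|\le5R^2$ for all $e$, a pair certifying $E$ can be found, with failure probability at most $n^{-5}$, using $\tilde O(n+R^{O(1)})$ rank queries. For matrices, $\tilde O(nk+k^{O(1)})$ operations suffice.

*Proof.* Put $K=20R^3$, so that $a$ and $c-b$ take values in $[-K,K]$. Put $T=121\lambda R^2K$.

A *run* performs $T$ rounds of a fresh process whose anchors form a common basis $P$. Before each round, form $C$ as in Section 5.1 and compute a pair $(I,\phi)$ certifying $C$. Draw $\theta$ uniformly from $\{-K+1,\dots,K\}$, and use the test
$$A=\{a\ge\theta\},\qquad B=\{c-b<\theta\},\qquad Z=P\cap A.$$
An element $e$ is uncovered with probability $v(e)/(2K)$. There are at most $e^{\lambda R}$ possible pairs $(I,\phi)$, so the argument of Section 5.1 shows that all tests are light with high probability.

Within each of the $O(R^2)$ weight classes, membership in $B$ is membership in one flat. Split the group tests by weight class. The round implementations of Sections 6 and 7 then give the claimed cost for a run. For matrices, the coloops need $R$ extra rows. Truncation is harmless because it changes the closure of no set of fewer than $R$ elements.

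*A common estimate.* Fix a multiset $H$ of at most $R^2$ elements. Let $v_t$ be the function $v$ in round $t$, and put $\mu=\sum_t v_t(H)/(2K)$. With high probability, the following cannot both hold:
$$v_t(H)\ge1\text{ for all }t,\qquad D(H)\le24\lambda^2\mu+20\lambda^3R^2.\tag{8}$$
Indeed, the second condition and Lemma 5 give $u(H)\le9\lambda R^2+\mu/3$. Lemma 1 gives $\mu\le2u(H)+2\lambda R^2$. Hence $\mu\le60\lambda R^2<T/(2K)$, contradicting the first condition.

*Finding an optimal basis.* Let $Q$ be optimal and suppose $P$ is not. We claim that some round finds $I$ with $2c(I)>c(P)+c(Q)$.

Otherwise, (7) gives $v_t(Q)\ge c(Q)-c(I)\ge1$ in every round. Since $P\subseteq C$, we have $Z\supseteq P\setminus B$. Averaging the quantity $\delta_t$ of Lemma 6 over $\theta$ and using (7),
$$\begin{aligned}2K\,\mathbb E_\theta\delta_t&\le2a(I)-(c-b)(P)-(c-b)(Q)+3v_t(Q)\\&\le2c(I)-c(P)-c(Q)+3v_t(Q)\ \le\ 3v_t(Q).\end{aligned}$$
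As $0\le\delta_t\le5R$, Lemma 1 gives $\sum_t\delta_t\le6\mu+5R\lambda$. By Lemma 6, (8) then holds for $H=Q$, a contradiction.

Each run therefore halves the gap, and $O(\log n)$ runs find an optimal basis.

*Finding its certificate.* Make one more run, with $P$ optimal and $I=P$ in every round. Let $\phi^*$ be the shortest-path function for $C=E$. In every round, $\phi^*\le\phi\le0$. We claim that some round has $\phi=\phi^*$, so we may return the function with the smallest sum.

Suppose not. For each $j\in I$, fix a simple path of length $\phi^*(j)$ ending at $j$ in the graph for $C=E$. Its first vertex has $\phi^*=0$, and hence $\phi=0$. Together these paths have at most $R^2$ arcs. Let $H$ be the multiset of elements defining these arcs.

For an arc from $i$ to $j$ defined by $e$, put
$$\sigma=\phi(j)-\phi(i)-c(j)+c(e).$$
Then $a(e)\le\phi(i)$ and $c(e)-b(e)\ge\phi(i)+\sigma$, so $v(e)\ge\sigma$. Summing along the paths gives
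$$\sum\sigma=\sum_{j\in I}(\phi(j)-\phi^*(j))\ge1.$$
Thus $v_t(H)\ge1$, and $\sum\max(-\sigma,0)\le\sum\max(\sigma,0)\le v_t(H)$.

By (L), the label of a covered $e$ can differ from the side of $i$ only when $\phi(i)+\sigma<\theta\le\phi(i)$. So the expected number of disagreements in round $t$, summed over the arcs, is at most $2v_t(H)/(2K)$. Lemma 1 gives $D(H)\le4\mu+\lambda R^2$. Thus (8) holds, a contradiction. ∎

### 8.3 Scaling

Divide the input weights by $2^\ell$, where $\ell=\lceil\log_2(c_{\max}+1)\rceil$. Write the current weights as $c+\eta$, with $c$ integral and $0\le\eta<1$. Initially $c=0$.

Use Lemma 9 to find $(I,\phi)$ certifying $E$ for $c$. Compute every $a(e)$ and $b(e)$ by binary search, with $O(\log n)$ span tests per element. For any common basis $Q$,
$$c(I)-c(Q)=\big(a(I)-a(Q)\big)+\big(b(I)-b(Q)\big)+(a+b-c)(Q).$$
The right side is a nonnegative integer combination of three kinds of numbers: the gaps between consecutive values of $a$, the gaps between consecutive values of $b$, and the slacks $a(e)+b(e)-c(e)$.

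Cap all these gaps and slacks at $R$, and shift the least values of $a$ and $b$ to zero. Let $\tilde c$ be the new $a+b$ minus the new slack. Then $|\tilde c|\le2R^2$, and for every common basis $Q$,
$$\min\{R,\ c(I)-c(Q)\}=\min\{R,\ \tilde c(I)-\tilde c(Q)\}.$$
Since $\eta(Q)-\eta(I)<R$, the weights $c+\eta$ and $\tilde c+\eta$ have the same optimal bases.

Replace the weights by $2(\tilde c+\eta)$. Their integer parts have absolute value at most $5R^2$, and they have one fewer fractional bit. After $\ell$ repetitions the weights are integral, and a final application of Lemma 9 returns an optimum. This proves Theorem 3. ∎
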